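\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Ob}{\overline{\Omega}}

\title{Nielsen Transformations of Generating Pairs\\ of Finite Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
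\maketitle

\begin{abstract}
The group $\SL(2,\Z)=\mathrm{Out}^+(\mathrm F_2)$ permutes the generating pairs of a finite simple group $G$, taken up to automorphisms of $G$. For most primes $p$, Meiri and Puder found an orbit for $G=\PSL(2,p)$, the Markoff orbit, on which the action is alternating or symmetric. This is a rank two counterpart of a theorem of Gilman and Evans.

We show that alternating groups govern the action for every large finite simple group. The orbit of almost every generating pair has exactly one primitive quotient, and $\SL(2,\Z)$ acts on this quotient as the full alternating or symmetric group.

For $G=\PSL(n,p)$ with $n\ge3$ fixed, we prove that the quotient identifies $(a,b)$ with $(a^{-1},b^{-1})$ and with nothing else. This determines the permutation group on the orbit up to index four, and shows that the corresponding modular curve has alternating or symmetric monodromy over the $j$-line. We deduce a local-global principle for square-free moduli.
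\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a finite non-abelian simple group, and let $\Sigma_r(G)$ be the set of generating $r$-tuples of $G$ modulo $\Aut(G)$. The automorphism group of the free group $\mathrm F_r$ acts on $\Sigma_r(G)$, and its orbits are the $T_r$-systems of $G$.

\begin{thm}[Gilman \cite{Gi}, Evans \cite{Ev}]\label{thm:GE}
If $r\ge3$, then on some $T_r$-system of $G$ the group $\Aut(\mathrm F_r)$ induces the alternating or the symmetric group.
\end{thm}

The proof uses a redundant generator. Related theorems for mapping class groups and braid groups \cite{DT,RV} fix $G$ and let the number of generators grow. For $r=2$ no generator is redundant, and the number of $T_2$-systems tends to infinity with $|G|$ \cite{GaS}.

What is known for $r=2$ mostly concerns $\PSL(2,p)$, where the orbits lie on Markoff surfaces. The orbits on the classical surface were studied in \cite{BGS,C24}, and transitivity for all primes was recently announced in \cite{Conn}. The $T_2$-systems of $\PSL(2,p)$ are classified for large $p$ in \cite{C26}, using \cite{KN}. Meiri and Puder \cite{MP} proved that for most primes the action on the Markoff orbit is alternating or symmetric; see also \cite{BBCL}. Their proof starts from the transitivity theorem of \cite{BGS} and works in trace coordinates. Here we treat all finite simple groups, and we use no information on what the orbits are.

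\subsection*{Simple Groups}

Write $\Sigma=\Sigma_2(G)$ and $\Gamma=\mathrm{Out}^+(\mathrm F_2)\cong\SL(2,\Z)$. From now on an \emph{orbit} is a $\Gamma$-orbit in $\Sigma$. A $T_2$-system consists of one or two orbits, and the orbits correspond to the components of the moduli space of elliptic curves with an absolute $G$-structure \cite{C18,C24}. A property holds for \emph{almost every orbit} if the orbits having it contain a proportion $1-o(1)$ of $\Sigma$ as $|G|\to\infty$.

\begin{thm}\label{thm:main}
Let $G$ range over all finite non-abelian simple groups. Almost every orbit $\Omega$ has a unique block system $\Ob$, with more than one block, on which $\Gamma$ acts primitively. The group induced on it is $\Alt(\Ob)$ or $\Sym(\Ob)$. Moreover, for every fixed $m_0$, almost every orbit satisfies $|\Ob|>m_0$.
\end{thm}

Thus the stabilizer of almost every generating pair lies in exactly one maximal subgroup of $\SL(2,\Z)$. A normal subgroup $N$ of $\Gamma$ is transitive on $\Omega$ unless $\Gamma/N$ maps onto $\Alt(\Ob)$ or $\Sym(\Ob)$. The theorem places no restriction on the rank or the field, so it covers $\Alt(n)$ and $\SL(n,2)$ as well as $E_8(q)$. Some orbits must be excluded: Chen, Lubotzky and Tiep \cite{CLT} showed that $\Gamma$ has fixed points in $\Sigma$ for infinitely many simple groups.

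\subsection*{Prime Moduli}

The center of $\Gamma$ is generated by $\iota\colon(a,b)\mapsto(a^{-1},b^{-1})$. It acts trivially on $\Sigma$ when $G=\PSL(2,p)$. In general the sets $\{x,\iota x\}$ are blocks, and $\Omega/\iota$ is the generic fiber of the modular curve over the $j$-line. For linear groups over prime fields there are no further blocks. Put
\[
D_m=\{v\in\F_2^m : \textstyle\sum v_i=0\}\rtimes\Alt(m).
\]
This is the commutator subgroup of $C_2\wr\Sym(m)$, and it has index four.

\begin{thm}\label{thm:psl}
Fix $n\ge3$, and let $G=\PSL(n,p)$ with $p$ prime. On almost every orbit $\Omega$ the involution $\iota$ acts freely and $\Ob=\Omega/\iota$. In particular $\Gamma$ acts on $\Omega/\iota$ as the alternating or symmetric group. The group $Q$ induced on $\Omega$ satisfies
\[
D_m\le Q\le C_2\wr\Sym(m),\qquad m=|\Omega|/2 .
\]
\end{thm}

\subsection*{Composite Moduli}

If $N=p_1\cdots p_k$ is square-free, then $\PSL(n,\Z/N\Z)=\prod\PSL(n,p_i)$, and its generating pairs up to automorphism form the product of the sets $\Sigma_2(\PSL(n,p_i))$.

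\begin{thm}\label{thm:comp}
Fix $n\ge3$. For every large prime $p$ there is a set $\mathcal O_p$ of orbits for $\PSL(n,p)$, covering a proportion $1-o(1)$ of $\Sigma$, with the following property. If $p_1,\dots,p_k$ are distinct and $\Omega_i\in\mathcal O_{p_i}$, then the image of $\Gamma$ in $\prod\Sym(\Omega_i)$ contains $\prod D_{|\Omega_i|/2}$. In particular, $\Gamma$ is transitive on $\Omega_1\times\cdots\times\Omega_k$.
\end{thm}

So for pairs lying in these orbits, equivalence modulo each prime factor of $N$ implies equivalence modulo $N$, however many factors there are.

\begin{rem}[What is not proved]
We expect that $\Ob=\Omega/\iota$ for almost every orbit of every large simple group, but we prove it only for the groups in Theorem \ref{thm:psl}. We do not classify the orbits, and we prove nothing about their expansion. All three theorems depend on the classification of finite simple groups.
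\end{rem}

Section \ref{sec:prelim} contains a criterion for a block to be a whole orbit, and the estimates we quote. Theorems \ref{thm:main}, \ref{thm:psl} and \ref{thm:comp} are proved in Sections \ref{sec:all}, \ref{sec:psl} and \ref{sec:comp}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Twists and blocks}

The group $\Gamma$ is generated by the twists
\[
\tau(a,b)=(a,ba),\qquad \sigma(a,b)=(ab,b),
\]
and $\sigma$ is conjugate to $\tau^{-1}$. We use the same notation for a pair and its class in $\Sigma$. A uniformly random pair generates $G$ with probability $1-o(1)$ \cite{Di,KL,LiS95}, and $\Aut(G)$ acts freely on generating pairs. Hence ``almost every orbit'' refers equally to the orbit of a uniformly random element of $G^2$.

Call a subset of $G$ \emph{coprime} if the orders of its elements have greatest common divisor $1$.

\begin{lem}\label{lem:collapse}
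Let $B$ be a block containing $(a,b)$. If $\tau^kB=B$ and $b\langle a^k\rangle$ is coprime, then $\sigma B=B$. If $\sigma^kB=B$ and $a\langle b^k\rangle$ is coprime, then $\tau B=B$.
\end{lem}

\begin{proof}
In the first case $B$ contains $(a,c)$ for all $c\in b\langle a^k\rangle$. If $c$ has order $d$, then $\sigma^d$ fixes $(a,c)$ and so stabilizes $B$. These exponents $d$ generate $\Z$. The second case is symmetric.
\end{proof}

A block stabilized by both twists is the whole orbit. Coprime twist orders are used in this way in \cite[Proposition 4.2]{MP}, and they also underlie the noncongruence criteria of \cite{WS,C18}.

\subsection*{Sampling along cosets}

Let $\mu$ be the uniform probability measure on $G$. For $\emptyset\ne X\subseteq G$, $h\in G$ and $H\le G$ put
\[
c_X(h)=\frac{\mu\{g: g\in X,\ gh\in X\}}{\mu(X)^2}-1,\qquad
v_X(H)=\frac1{|H|}\sum_{h\in H}c_X(h).
\]
The function $g\mapsto|gH\cap X|/(\mu(X)|H|)$ has mean $1$ and variance $v_X(H)$. It is also the density of $xh$, where $x\in X$ and $h\in H$ are independent and uniform. Therefore $v_X(H)$ can only decrease when $H$ grows, and:
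\begin{itemize}
\item[(S1)] A uniformly random coset $gH$ misses $X$ with probability at most $v_X(H)$.
\item[(S2)] The law of $xh$ is within $v_X(H)^{1/2}$ of $\mu$ in total variation.
\end{itemize}
Let $\rho(h)$ be the maximum of $|\chi(h)|/\chi(1)$ over the non-trivial irreducible characters of $G$, and let $\eta(H)$ be the average of $\rho$ over $H$. If $X$ is closed under conjugation and $1_X/\mu(X)=\sum f_\chi\chi$, then $c_X(h)=\sum_{\chi\ne1}|f_\chi|^2\chi(h)/\chi(1)$. By Parseval's identity,
\begin{equation}\label{eq:eta}
|c_X(h)|\le\rho(h)/\mu(X),\qquad v_X(H)\le\eta(H)/\mu(X).
\end{equation}

\subsection*{Quoted estimates}

\begin{itemize}
\item[(E1)] \cite{BPS} For every prime $\ell$, the proportion of elements of order prime to $\ell$ is at least $26/(27\sqrt n)$ in $\Alt(n)$, at least $1/(2d)$ in a simple classical group of dimension $d$, and at least $1/15$ in an exceptional group.
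\item[(E2)] \cite{LaS} Fix $0<\theta<1$, and let $\chi$ be an irreducible character of $\Sym(n)$. If $g$ has at most $n^{\theta}$ cycles, then $|\chi(g)|\le\chi(1)^{\theta+o(1)}$. If $g$ has at most $n^{1-\theta}$ fixed points, then $|\chi(g)|\le\chi(1)^{1-\theta/2+o(1)}$. The error terms are uniform in $g$ and $\chi$.
\item[(E3)] \cite{LiS04} For fixed $s>0$, the non-linear irreducible characters of $\Sym(n)$ satisfy $\sum\chi(1)^{-s}=O(n^{-s})$.
\item[(E4)] \cite{Gl} In a simple group of Lie type with field parameter $q$, we have $\rho(h)\ll q^{-1/2}$ for all $h\ne1$.
\item[(E5)] \cite{LST} In a simple classical group, if every eigenspace of (a lift of) $h$ on the natural module over $\overline{\F}_q$ has codimension at least $k$, then $\rho(h)\le q^{-\sqrt k/481}$.
\end{itemize}

\section{Alternating Group for All Large Simple Groups}\label{sec:all}

\subsection{The primitive quotients of an orbit}

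By passing to subsequences, it is enough to prove Theorem \ref{thm:main} when $G$ runs through alternating groups, through groups of one fixed Lie type, or through classical groups whose rank tends to infinity. We assume this throughout the section. The theorem follows from two propositions, which are proved in the later subsections.

\begin{prop}\label{prop:data}
One can choose integers $L_1,L_2$, non-empty sets $\A_i\subseteq\{g\in G:g^{L_i}\ne1\}$, and a family $\mathcal F$ of non-empty subsets of $G$ containing $\A_1$ and $\A_2$, such that the following hold for $v=\sum_{X\in\mathcal F}v_X$.
\begin{enumerate}
\item The order of every element of $G$ divides $L_1$ or $L_2$. Every set that meets all members of $\mathcal F$ is coprime.
\item $v(\langle g^{L_1}\rangle)=o(\mu(\A_2))$ uniformly for $g\in\A_1$, and $v(\langle g^{L_2}\rangle)=o(1)$ uniformly for $g\in\A_2$.
\item For every fixed $k\ge1$, we have $v(\langle g^k\rangle)=o(1)$ for all but $o(|G|)$ elements $g$.
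\end{enumerate}
\end{prop}

\begin{prop}\label{prop:recog}
Let $\Gamma$ act primitively on a finite set. Suppose that $\tau^{L_1}$ and $\tau^{L_2}$ have disjoint supports, and that the permutations $\sigma^{L_1}$ and $\tau^{L_2}$ do not commute. Then the image of $\Gamma$ is the alternating or symmetric group, of degree at least $5$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{prop:data} and \ref{prop:recog}]
Choose $(a,b)$ uniformly in $\A_2\times\A_1$. Multiply $b$ by a uniform element of $\langle a^{L_2}\rangle$, and call the result $b_1$. By (S2) and (2), the pair $(a,b_1)$ is within $o(1)$ of uniform on $\A_2\times G$. Now multiply $a$ by a uniform element of $\langle b_1\rangle$. By (S2) and (3), the new pair is within $o(1)$ of uniform on $G^2$. Both steps preserve the orbit. So it suffices to prove the assertions, with probability $1-o(1)$, for the orbit $\Omega$ of $(a,b)$.

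With probability $1-o(1)$,
\begin{equation}\label{eq:good}
\text{each of }a\langle b^{L_1}\rangle\text{ and }b\langle a^{L_2}\rangle\text{ meets every member of }\mathcal F .
\end{equation}
Indeed, given $b$, the first coset fails with probability at most $v(\langle b^{L_1}\rangle)/\mu(\A_2)$ by (S1). Given $a$, the second coset equals $b_1\langle a^{L_2}\rangle$, so it is within $o(1)$ of a uniform coset, and (S1) applies again.

Assume \eqref{eq:good}. The elements $a$ and $b$ have different orders, so $|\Omega|>1$. Let $\Ob$ be any block system with more than one block on which $\Gamma$ is primitive, and let $B$ be the block of $(a,b)$. Then $\sigma^{L_1}B\ne B$. Otherwise Lemma \ref{lem:collapse} would give first $\tau B=B$ and then $\sigma B=B$.

On the other hand, some $c=ba^{jL_2}$ lies in $\A_2$. Then $c^{L_2}\ne1$, so $c^{L_1}=1$, and $\sigma^{L_1}$ stabilizes the block $\tau^{jL_2}B$. Hence $\sigma^{L_1}$ and $\tau^{L_2}$ do not commute on $\Ob$. By (1), every point of $\Omega$ is fixed by $\tau^{L_1}$ or by $\tau^{L_2}$, and so the same is true of every block. Proposition \ref{prop:recog} shows that $\Gamma$ induces $\Alt(\Ob)$ or $\Sym(\Ob)$. Note that both $\tau^{L_1}$ and $\tau^{L_2}$ are non-trivial on $\Ob$.

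Suppose that $\Ob_1$ and $\Ob_2$ are two different such systems. The image $R$ of $\Omega$ in $\Ob_1\times\Ob_2$ is an orbit, and it is not the graph of a bijection. Both actions are doubly transitive. If their permutation characters differ, then $R$ is the whole product. If the characters agree, then the two actions are isomorphic, because natural actions of an alternating or symmetric group with equal characters are isomorphic. In that case $R$ is the complement of the graph of a bijection. In both cases $R$ contains a pair $(B_1,B_2)$ with $\tau^{L_i}B_i\ne B_i$ for $i=1,2$. A point of $B_1\cap B_2$ is then moved by both $\tau^{L_1}$ and $\tau^{L_2}$, which is impossible.

Finally, fix $m_0$ and put $k=m_0!$. By (3) and (S1), for almost every pair $(a,b)\in G^2$ the cosets $b\langle a^k\rangle$ and $a\langle b\rangle$ are coprime. By Lemma \ref{lem:collapse}, $\tau^k$ is then non-trivial on $\Ob$, so $|\Ob|>m_0$.
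\end{proof}

\subsection{Recognizing the alternating group}

We use the following result in place of the theorems of Jordan and of Guralnick--Magaard used in \cite{MP}.

\begin{thm}[Guest--Spiga {\cite[Theorem 1.1]{GuS}}]\label{thm:GS}
Let $Q$ be a finite primitive group. Suppose that some $g\in Q$ has no cycle whose length is the order of $g$. Then there are $m\ge5$ and $k,r\ge1$ such that $\Alt(m)^r\le Q\le\Sym(m)\wr\Sym(r)$ in the product action on $\Delta^r$, where $\Delta$ is the set of $k$-subsets of $\{1,\dots,m\}$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:recog}]
The permutations $g=\tau^{L_1}$ and $h=\tau^{L_2}$ are non-trivial, since $\sigma$ is conjugate to $\tau^{-1}$. No point is moved by both, so Theorem \ref{thm:GS} applies to $\tau$.

Suppose that $g$ permutes the $r$ coordinates non-trivially. Its fixed points then satisfy an equation $x_j=\varphi(x_i)$ with $i\ne j$ and $\varphi$ a bijection of $\Delta$. So $h$ fixes all points violating this equation. These make up more than $1/|\Delta|$ of all points, so $h$ lies in $\Sym(m)^r$. They also project onto every coordinate, so $h=1$, a contradiction. Thus $g$, and likewise $h$, lies in $\Sym(m)^r$. If they had non-trivial components in two different coordinates, they would move a common point. Hence both act in a single coordinate $i$.

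Suppose that $2\le k\le m-2$. Choose letters $x,y$ with $g_ix\ne x$ and $h_iy\ne y$. The graph with edges $\{x,g_ix\}$ and $\{y,h_iy\}$ is bipartite, with sides of size at most two. A $k$-set containing one side and avoiding the other is moved by both $g_i$ and $h_i$, a contradiction. So $\Delta$ is the natural $\Sym(m)$-set.

The conjugate $\sigma^{L_1}$ of $g^{-1}$ also acts in a single coordinate. That coordinate is $i$, because $\sigma^{L_1}$ does not commute with $h$. Since $\tau$ centralizes $g$ and $\sigma$ centralizes $\sigma^{L_1}$, both twists fix the index $i$. A primitive group is transitive on the coordinates, so $r=1$.
\end{proof}

\subsection{Sampling in alternating groups}

\begin{proof}[Proof of Proposition \ref{prop:data} for $G=\Alt(n)$]
Let $P_1$ be the set of primes in $[n-n^{0.6},n-2]$, and $P_2$ the set of primes in $[n-n^{0.95},n-n^{0.6})$. Put $L_i=n!/\prod_{\ell\in P_i}\ell$. Then $g^{L_i}\ne1$ exactly when $g$ has a cycle of length $\ell\in P_i$, and in this case that cycle generates $\langle g^{L_i}\rangle$. This cannot happen for both values of $i$. The proportion of such $g$ is $\sum_{\ell\in P_i}1/\ell$. The prime number theorem holds in intervals of length at least $n^{7/12+\varepsilon}$ near $n$ \cite{Hu}, so this proportion is $n^{-0.4+o(1)}$ for $i=1$ and $n^{-0.05+o(1)}$ for $i=2$.

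Let $\beta_\ell$ be the proportion of elements whose order is divisible by the prime $\ell$. Counting cycles of length divisible by $\ell$ gives $\beta_\ell\le2(1+\log n)/\ell$, so $\sum_\ell\beta_\ell\ll\log^2n$. We can therefore partition the primes up to $n$ into $O(\log^2n)$ classes, each of which is a singleton or has $\sum\beta_\ell\le1/2$. For each class take the set of elements whose order is divisible by no prime in the class. By (E1) these sets have density $\gg n^{-1/2}$.

Let $\mathcal F$ consist of these sets and the two sets $\{g:g^{L_i}\ne1\}$, after deleting from each all permutations with more than $\log^2n$ cycles. The last two become $\A_1$ and $\A_2$. The deletion removes a proportion smaller than any power of $1/n$, because $2^{\#\mathrm{cycles}}$ has mean $n+1$ on $\Sym(n)$. Property (1) is now clear.

Every $X\in\mathcal F$ is invariant under conjugation by $\Sym(n)$. Expanding its indicator in characters of $\Sym(n)$ gives
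\[
c_X(h)=\frac12\sum_{\chi(1)>1}\big(\E_{x\in X}\chi(x)\big)^2\,\frac{\chi(h)}{\chi(1)} .
\]
By (E2), $|\chi(x)|\le\chi(1)^{o(1)}$ on $X$. If $h$ has at most $n^{1-\theta}$ fixed points, then (E2) and (E3) give $|c_X(h)|\le n^{-\theta/2+o(1)}$. For every $h$ we have $|c_X(h)|\le1/\mu(X)\ll n^{1/2}$. So if a proportion $\delta$ of the elements of $H$ have more than $n^{1-\theta}$ fixed points, then
\[
v(H)\le n^{o(1)}\big(n^{-\theta/2}+\delta n^{1/2}\big).
\]
For $H=\langle g^{L_1}\rangle$ with $g\in\A_1$, take $\theta=0.4$ and $\delta\le2/n$. We get $v(H)\le n^{-0.2+o(1)}=o(\mu(\A_2))$. For $\A_2$ take $\theta=0.05$. This proves (2).

If $g$ has at most $\log^2n$ cycles, then the mean number of fixed points on $\langle g^k\rangle$ is the number of cycles of $g^k$, which is at most $k\log^2n$. With $\theta=0.05$, Markov's inequality gives $\delta\le n^{-0.95+o(1)}$. This proves (3).
\end{proof}

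\subsection{Sampling in groups of Lie type}\label{sec:lie}

Let $\widetilde G$ be the simply connected group of Lie type covering $G$. Let $p$ be the characteristic, $r$ the absolute rank and $W$ the Weyl group. The Steinberg endomorphism acts on the reflection representation as $q\phi$, with $\phi$ of finite order. For $w\in W$, the maximal torus $T_w\le\widetilde G$ has order $f_w(q)$, where $f_w$ is the characteristic polynomial of $w\phi$. We use a standard consequence of Steinberg's count of unipotent elements and of maximal tori (see \cite{NP}):
\begin{itemize}
\item[(T)] Up to conjugacy, the semisimple part of a uniform element of $\widetilde G$ is distributed as a uniform element of $T_w$, with $w$ uniform in $W$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:data} for groups of Lie type]
Below we choose disjoint sets $W_1,W_2\subseteq W$. Put $\Lambda=\log|G|$ and
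\[
L_i=|\widetilde G|_p\prod_{w\notin W_i}|T_w|,\qquad
\A_i=\{g\in G:\eta(\langle g^{L_i}\rangle)\le\Lambda^{-4}\}.
\]
Let $\mathcal F$ consist of $\A_1$, $\A_2$ and, for each prime $\ell$ dividing $|G|$, the set of elements of order prime to $\ell$. Every element order divides some $|\widetilde G|_p|T_w|$, so (1) holds. It is enough to prove that
\begin{equation}\label{eq:lie}
\mu(\A_i)\gg\Lambda^{-1},\qquad\text{and}\qquad
\eta(\langle g^k\rangle)\le\Lambda^{-4}\ \text{ for almost every }g .
\end{equation}
Indeed, $\mathcal F$ then has $O(\Lambda)$ members, each of density $\gg\Lambda^{-1}$ by (E1). So $v(H)\ll\Lambda^2\eta(H)$ by \eqref{eq:eta}, and (2) and (3) follow.

\medskip\noindent\textbf{Case 1: the Lie type is fixed.}
Let $W_1$ be the set of $w$ for which $w\phi$ is $W$-conjugate to a (twisted) Coxeter element, and let $W_2$ be its complement. Let $h$ be the (twisted) Coxeter number. By Springer's theory of regular elements \cite{Sp}, $e^{2\pi i/h}$ is a root of $f_w$ exactly when $w\in W_1$, and for these $w$ we have $f_w(1)\ne0$. On the other hand $f_1(1)=0$. So for each $i$ there is $w\in W_i$ such that $f_w$ has a root which is not a root of $P=\prod_{w'\notin W_i}f_{w'}$.

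The polynomial $\gcd(f_w,P^r)$ then has degree less than $r$. B\'ezout's identity gives $\gcd(f_w(q),P(q)^r)\ll q^{r-1}$; for the Suzuki and Ree groups one works in $\Z[\sqrt p]$ and takes norms. Since $T_w$ has $r$ generators and order prime to $p$, the kernel of its $L_i$-th power map has order dividing this number. Hence the group of $L_i$-th powers in $T_w$ has order $\gg q$. For fixed $k$, the group of $k$-th powers in any maximal torus also has order $\gg q$.

An abelian group with $r$ generators has at most $K^{r+1}$ elements of order at most $K$. So in each of these groups, all but a proportion $O(q^{-1/2})$ of the elements have order at least $q^{1/(2r+2)}$. Passing to $G$ changes orders by a bounded factor. By (E4), $\eta(H)\le1/|H|+O(q^{-1/2})$. Together with (T) this proves \eqref{eq:lie}. It also shows that, for some $c>0$ depending on the type,
\begin{equation}\label{eq:meaneta}
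\E_g\,\eta(\langle g\rangle)\ll q^{-c}.
\end{equation}

\medskip\noindent\textbf{Case 2: $G$ is classical and $r\to\infty$.}
Here $w\phi$ is a signed permutation of $n\in\{r,r+1\}$ coordinates, and the underlying permutation is uniform in $\Sym(n)$. A cycle of length $e$ gives an eigenvalue on the natural module. This eigenvalue is a homomorphism $\lambda$ from $T_w$ to a cyclic group of order $q^e\pm1$, with image of index at most $q+1$. The order of $T_w$ divides the product of these numbers $q^e\pm1$ over the cycles.

Suppose that $e\ge\sqrt n$, and that $L$ is an integer for which the group $\lambda(T_w)^L$ has order $N\ge q^{0.9e}$. Let $g$ have semisimple part $s$, with $s$ uniform in $T_w$. We claim that
\begin{equation}\label{eq:claim}
\eta(\langle g^L\rangle)\le\Lambda^{-4}\quad\text{with probability }1-o(1).
\end{equation}
Choose $j$ uniformly modulo $|\widetilde G|$. The element $\lambda(s)^{Lj}$ takes any given value with probability at most $\E_j\gcd(j,N)/N\le d(N)/N$, where $d$ is the divisor function. At most $2q^{2e/3}$ elements of $\overline{\F}_q$ have degree at most $e/3$ over $\F_{q^2}$. So, outside an event of probability at most $q^{-e/5}$, the element $g^{Lj}$ has more than $e/3$ distinct eigenvalues. By (E5), $\E\,\eta(\langle g^L\rangle)\ll q^{-cn^{1/4}}$ for an absolute $c>0$. Since $\Lambda\ll n^2\log q$, Markov's inequality gives \eqref{eq:claim}.

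Almost every $w$ has a cycle of length at least $\sqrt n$. So \eqref{eq:claim} with $L=k$ gives the second half of \eqref{eq:lie}.

For the first half, choose distinct primes $e_1,e_2\in(n/2,n]$. Let $W_i$ consist of the $w$ with a cycle of length $e=e_i$; it has density $1/e$. A prime dividing both $q^e\pm1$ and $L_i$ divides $q^{2e}-1$ and some $q^{2e'}-1$ with $e\nmid e'$. Hence it divides $q^2-1$. The part of $q^e\pm1$ composed of such primes is at most $e(q+1)$. So $\lambda(T_w)^{L_i}$ has order at least $(q^e-1)/(e(q+1)^2)\ge q^{0.9e}$. By \eqref{eq:claim} and (T), $\mu(\A_i)\ge(1-o(1))/n$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{The Blocks for $\PSL(n,p)$}\label{sec:psl}

In this section $n\ge3$ is fixed, $G=\PSL(n,p)$ and $\widetilde G=\SL(n,p)$. Implied constants may depend on $n$. A property holds \emph{generically} on a geometrically irreducible variety over $\mathbb Q$ if it holds on a non-empty Zariski open set. By the Lang--Weil estimate, such an open set contains all but a proportion $O(1/p)$ of the $\F_p$-points.

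\subsection{Two random points in one block}

On each orbit satisfying Theorem \ref{thm:main} take the blocks of $\Ob$, and on the other orbits take singletons. Choose $x\in\Sigma$ uniformly, and choose $y$ uniformly in the block of $x$. Then choose representatives $(a,b),(a',b')\in\widetilde G^2$ of $x$ and $y$, uniformly and independently. Let $\PP$ be the resulting law. It is symmetric in the two pairs, and it is invariant under applying $\sigma$ or $\tau$ to both. Each pair has density at most $1+o(1)$ with respect to the uniform measure on $\widetilde G^2$.

Let $\I\subseteq\widetilde G$ be the set of matrices with irreducible characteristic polynomial. Its density is $1/n+o(1)$. Write $g'\sim g$ if $g'$ has the same characteristic polynomial as $\zeta g$ or $\zeta g^{-1}$ for some scalar $\zeta\in\widetilde G$. We prove the following two propositions in the next subsections, the second by means of the first.

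\begin{prop}\label{prop:eigen}
$\PP(b\in\I,\ b'\not\sim b)=o(1)$.
\end{prop}

\begin{prop}\label{prop:pair}
$\PP(a\in\I,\ y\notin\{x,\iota x\})=o(1)$ and $\PP(x=\iota x)=o(1)$.
\end{prop}

Every orbit is a union of $\sigma$-cycles. So \eqref{eq:eta} and \eqref{eq:meaneta} give the following.
\begin{itemize}
\item[(O)] Let $X\subseteq G$ be $\Aut(G)$-invariant. The proportion of points in the orbit of $x$ whose first entry lies in $X$ differs from $\mu(X)$ by $O(p^{-c})$ in mean square. The same holds for the second entry.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:psl} assuming Proposition \ref{prop:pair}]
The conditional probability of $y\notin\{x,\iota x\}$ given $x$ is constant on each orbit, and it is either $0$ or at least $1/3$. By (O), in almost every orbit at least $1/(2n)$ of the points have first entry in $\I$. So by Proposition \ref{prop:pair}, in almost every orbit the block of $x$ is contained in $\{x,\iota x\}$, and $x\ne\iota x$. The central element $\iota$ acts trivially on $\Ob$. Hence $\Ob=\Omega/\iota$.

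We may assume that $m\ge8$. The group $Q\cap\F_2^m$ is an $\Alt(m)$-submodule containing $\iota$. It therefore equals $\langle\iota\rangle$ or contains the submodule $E$ of vectors with sum zero.

Suppose that it equals $\langle\iota\rangle$. The preimage $Q_0$ of $\Alt(m)$ in $Q$ is then a central extension of $\Alt(m)$ by $C_2$. A point stabilizer splits it over $\Alt(m-1)$, so it is not the Schur cover, and $Q_0\cong C_2\times\Alt(m)$. As $\Alt(m-1)$ has no subgroup of index two, the normal subgroup $[Q_0,Q_0]$ of $Q$ has two orbits on $\Omega$. These form a second primitive block system, contrary to Theorem \ref{thm:main}.

Thus $E\le Q$. The group $Q/E\le C_2\times\Sym(m)$ has commutator subgroup $\Alt(m)$, so $Q\ge D_m$.
\end{proof}

\subsection{Irreducibility is shared within a block}

Call a prime $\ell$ \emph{primitive} if $p$ has order $n$ modulo $\ell$. An element of $\widetilde G$ whose order has a primitive prime factor lies in $\I$. For $g\in\I$, let $H_g$ be the largest subgroup of $\langle g\rangle$ whose order is a product of primitive primes.

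The centralizer of $g\in\I$ is cyclic of order $(p^n-1)/(p-1)$. The part $N$ of this number composed of primitive primes is at least $\Phi_n(p)/n\gg p^2$. So the average of $1/|H_g|$ over $\I$ is $O(d(N)/N)\le p^{-2+o(1)}$.

Every $1\ne h\in H_g$ lies in $\I$, so the centralizer bound gives $|\chi(h)|\ll p^{(n-1)/2}$. Non-trivial irreducible characters have degree $\gg p^{n-1}$ \cite{LaSe}. Hence $\rho(h)\ll p^{-3/2}$ for $n\ge4$. For $n=3$ the character table \cite{SF} gives $|\chi(h)|\le3$, so $\rho(h)\ll p^{-2}$. In all cases
\begin{equation}\label{eq:singer}
\E_{g\in\I}\,\eta(H_g)\ll p^{-3/2}.
\end{equation}
What matters is that this is much smaller than $1/p$, which allows us to condition on a hypersurface later.

\begin{lem}\label{lem:irr}
The probability that exactly one of $b,b'$ lies in $\I$ is $O(p^{-4/3})$.
\end{lem}

\begin{proof}
By symmetry, consider the event that $b\in\I$ and $b'\notin\I$. Then $x\ne y$, so their block $B$ belongs to $\Ob$ and is not a whole orbit. Let $k$ be the order of $b'$. Then $\sigma^k$ fixes $y$ and stabilizes $B$. As $k$ has no primitive prime factor, $\langle b^k\rangle\supseteq H_b$, so $B$ contains $(c,b)$ for all $c\in aH_b$. By Lemma \ref{lem:collapse}, one of the following holds, with orders taken in $G$:
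\begin{enumerate}
\item[(i)] $aH_b$ is not coprime;
\item[(ii)] fewer than $1/(2n)$ of the elements of $aH_b$ lie in $\I$;
\item[(iii)] for at least $1/(2n)$ of the elements $c\in aH_b$, we have $c\in\I$ and $bH_c$ is not coprime.
\end{enumerate}
These events depend only on $(a,b)$, which we may take to be uniform. The order of $G$ has $O(\log p)$ prime factors. So by (E1), (S1), \eqref{eq:eta} and \eqref{eq:singer}, event (i) has probability $O(p^{-3/2}\log p)$. By Chebyshev's inequality, (ii) has probability $O(p^{-3/2})$. If $c$ is uniform in $aH_b$, then $c$ is uniform in $\widetilde G$ and independent of $b$. So the bound for (i), with the two entries exchanged, and Markov's inequality give $O(p^{-3/2}\log p)$ for (iii).
\end{proof}

Let $\J\subseteq\SL_n$ be the variety of non-semisimple matrices with exactly $n-1$ distinct eigenvalues. It is irreducible of codimension one. Its $\F_p$-points, also denoted $\J$, have density $\mu(\J)\asymp1/p$. The other non-semisimple elements have density $O(p^{-2})$.

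\begin{lem}\label{lem:transfer}
Uniformly over $\sigma$-invariant events $\mathcal E$,
\[
\PP(\mathcal E,\ b\in\I,\ a\in\J)=\mu(\J)\big(\PP(\mathcal E,\ b\in\I)+o(1)\big).
\]
In particular $\PP(a\in\J)\asymp1/p$.
\end{lem}

\begin{proof}
Averaging over the powers of $\sigma$ replaces the indicator of $a\in\J$ by the proportion of $a\langle b\rangle$ lying in $\J$. By \eqref{eq:eta} and \eqref{eq:singer}, the average of $v_\J(\langle b\rangle)\le v_\J(H_b)$ over $b\in\I$ is $O(p^{-1/2})$.
\end{proof}

\subsection{Twisting by a transvection}

Let $a\in\J$ have Jordan decomposition $a=su$. Then $u=1+e\xi$, where $e$ is a column vector, $\xi$ is a row vector and $\xi e=0$. If $\lambda$ is the double eigenvalue, then $se=\lambda e$ and $\xi s=\lambda\xi$. For $g\in\GL_n$ define the rational function
\[
F_g(z)=\xi(z-g)^{-1}ge=z\,\xi(z-g)^{-1}e .
\]
It vanishes at $0$ and $\infty$, and
\begin{equation}\label{eq:pencil}
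\det(z-gu^j)=\det(z-g)\,\big(1-jF_g(z)\big).
\end{equation}
Call $F_g$ \emph{good} if it has degree $n$, simple zeros, and $2n-2$ distinct critical values. In characteristic zero or greater than $n$, the geometric monodromy group of a good function is $\Sym(n)$, since it is transitive and generated by transpositions.

We attach a number $w_{P,P'}$ to each two zeros $P,P'$ of a good function $F$. Choose a coordinate $t$ on the projective line with $t(P)=0$ and $t(P')=\infty$. Write $F=c_1t+\cdots$ near $P$ and $F=c_2/t+\cdots$ near $P'$, and put $w_{P,P'}=c_1c_2\ne0$. This does not depend on $t$, so it is invariant under M\"obius changes of the variable $z$. For $F=F_g$ and finite zeros $P,P'$, writing $\dot F=dF/dz$,
\begin{gather*}
w_{0,\infty}=-(\xi ge)(\xi g^{-1}e),\qquad w_{P,\infty}=(\xi ge)\,\dot F(P),\\
w_{P,P'}=-(P-P')^2\dot F(P)\dot F(P').
\end{gather*}
In particular, \emph{$w_{0,\infty}$ does not change when $g$ is replaced by $gs$}. Let $\mathcal W(g)$ be the set of values $w_{P,P'}$ with $\{P,P'\}\ne\{0,\infty\}$. The next lemma says that all of these do change.

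\begin{lem}\label{lem:generic}
Fix $J\ge1$. For generic $(a,b)\in\J\times\SL_n$, the functions $F_{bs^i}$ with $0\le i<J$ are good, and the sets $\mathcal W(bs^i)$ are pairwise disjoint.
\end{lem}

\begin{proof}
The conditions are open, so it is enough to satisfy each one separately over $\mathbb C$. Multiplying $g$ by a scalar only rescales $z$, so we may work in $\GL_n$.

A general rational function of degree $n$ is good and has simple poles. After moving two of its zeros to $0$ and $\infty$, the partial fraction expansion of $F(z)/z$ exhibits it as some $F_g$. This proves the first assertion.

For the second, let $e$ be the first basis vector and $\xi$ the last coordinate. Then $s$ ranges over an open subset of the torus of diagonal matrices with equal first and last entries. Power maps of this torus are onto. So it suffices to find $b$, and $s$ in the torus, with $F_b$ and $F_{bs}$ good and $\mathcal W(b)\cap\mathcal W(bs)=\emptyset$.

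Take $b$ generic and $s_t=\diag(1,t,\dots,t,1)$. By Cramer's rule,
\[
F_{bs_t}(z)=\frac{z\,R(z,t)}{\det(z-bs_t)},
\]
where $\pm R$ is the minor of $z-bs_t$ obtained by deleting the first row and the last column. It is homogeneous of degree $n-2$ in $(z,t)$. So the zeros other than $0,\infty$ are the points $ty$, where $y$ runs through the roots of $R(y,1)$.

Let $C$ be the central $(n-2)\times(n-2)$ submatrix of $b$. The roots $y$ are the eigenvalues of the matrix $(b_{kl}-b_{k1}b_{nl}/b_{n1})_{1<k,l<n}$. This is a generic rank one perturbation of $C$, so $\det(y-C)\ne0$. As $t\to\infty$,
\[
\det(ty-bs_t)=t^n\big(y^2\det(y-C)+o(1)\big),\qquad\text{so}\qquad \dot F_{bs_t}(ty)=O(t^{-2}).
\]
Hence $w_{ty,\infty}$ and $w_{ty,ty'}$ tend to $0$. They are rational functions of $t$ that do not vanish at $t=1$, so they are non-constant.

Finally, $F_{g^{-1}}(1/z)=-F_g(z)$, and $F_{(bs_t)^{-1}}=F_{b^{-1}s_{1/t}}$ because $s_t$ fixes $e$ and $\xi$. So the same argument for $b^{-1}$ shows that $w_{ty,0}$ is non-constant. For general $t$, all these values avoid the finite set $\mathcal W(b)$.
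\end{proof}

\begin{lem}\label{lem:cheb}
Let $F_1,F_2\in\F_p(z)$ be good of degree $n$. Suppose that, for all but $o(p)$ values $t\in\F_p$, the fiber $F_1=t$ is irreducible over $\F_p$ exactly when the fiber $F_2=t$ is. Then for large $p$ we have $F_1=F_2\circ M$ with $M\in\mathrm{PGL}(2,p)$.
\end{lem}

\begin{proof}
Let $A\le\Sym(n)^2$ be the Galois group over $\F_p(t)$ of the compositum of the two splitting fields, and let $A^0\trianglelefteq A$ be the geometric group. The latter maps onto both factors. By the Chebotarev theorem for function fields, the Frobenius classes equidistribute in a coset of $A^0$, with error $O(p^{-1/2})$. So for every element of this coset, one entry is an $n$-cycle exactly when the other is.

Let $A^0\cap(1\times\Sym(n))=1\times K$. Then $K$ is normal in $\Sym(n)$, and one of its cosets consists of $n$-cycles. If $K\supseteq\Alt(n)$, every coset contains the identity or a transposition. For $n=4$, the coset of a $4$-cycle modulo the Klein group contains a transposition. Hence $K=1$, and $A^0$ is the graph of an automorphism of $\Sym(n)$.

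Such a graph is its own normalizer, so $A=A^0$. The automorphism preserves $n$-cycles, so it is inner, also when $n=6$. Therefore the two extensions of $\F_p(t)$ defined by $F_1$ and $F_2$ are isomorphic.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eigen}]
Let $\PP_\J$ be the law $\PP$ conditioned on $a\in\J$. It is $\tau$-invariant, and events of $\PP$-probability $o(1/p)$ have $\PP_\J$-probability $o(1)$. The event $b'\not\sim b$ is $\sigma$-invariant. So by Lemma \ref{lem:transfer} it is enough to show that $\PP_\J(b'\not\sim b)=o(1)$.

Write $a=su$ and $a'=s'u'$ for the Jordan decompositions. Unipotent elements have order dividing $p$. So for any integers $i,j$, the Chinese remainder theorem gives a power of $\tau$ which replaces $(b,b')$ by $(bs^iu^j,\,b's'^iu'^j)$.

Fix $J$. By Lemma \ref{lem:irr}, invariance and Markov's inequality, the following holds with $\PP_\J$-probability $1-o(1)$. For every $0\le i<J$ and all but $o(p)$ values $j\in\F_p$,
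\begin{equation}\label{eq:match}
bs^iu^j\in\I\iff b's'^iu'^j\in\I .
\end{equation}
We may also assume that $(a,b)$ satisfies Lemma \ref{lem:generic}. By \eqref{eq:pencil} and the Chebotarev theorem, the left side of \eqref{eq:match} holds for a proportion $1/n+o(1)$ of the $j$. Hence $u'\ne1$. After discarding an event of $\PP$-probability $O(p^{-2})$, we may assume that $a'\in\J$ and that $(a',b')$ also satisfies Lemma \ref{lem:generic}.

Let $F'_g$ denote the functions formed with $u'$. Lemma \ref{lem:cheb} gives M\"obius maps $M_i$ with
\[
F_{bs^i}=F'_{b's'^i}\circ M_i\qquad(0\le i<J).
\]
If $M_i$ does not preserve $\{0,\infty\}$, then the invariant $w_{0,\infty}$ of $F'_{b's'^i}$ lies in $\mathcal W(bs^i)$. This invariant does not depend on $i$, and the sets $\mathcal W(bs^i)$ are disjoint. So this happens for at most one $i$.

For the other $i$ we have $M_i(z)=\zeta z^{\pm1}$. By \eqref{eq:pencil}, the poles of the two functions are the eigenvalues of $bs^i$ and of $b's'^i$, with multiplicity. Taking determinants gives $\zeta^n=1$, so $b's'^i\sim bs^i$. By invariance,
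\[
J\cdot\PP_\J(b'\not\sim b)=\sum_{0\le i<J}\PP_\J(b's'^i\not\sim bs^i)\le1+o(1).
\]
Since $J$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Recovering the pair}

The next lemma is the generic case of a theorem of Loewy \cite{Lo}. We include a short proof.

\begin{lem}\label{lem:minors}
If $b$ is generic and $b'$ has the same principal minors, then $b'$ is conjugate by a diagonal matrix to $b$ or to its transpose $b^{\mathsf T}$. Generically, $b$ is not diagonally conjugate to $b^{\mathsf T}$.
\end{lem}

\begin{proof}
Put $\alpha_{ik}=b'_{ik}/b_{ik}$ and $\beta_{ik}=b_{ki}/b_{ik}$. For distinct $i,k,l$ write $\partial\alpha=\alpha_{ik}\alpha_{kl}\alpha_{li}$, and define $\partial\beta$ in the same way. Generically $\partial\beta\ne1$, which gives the second assertion.

The minors of size one and two give $\alpha_{ii}=1$ and $\alpha_{ik}\alpha_{ki}=1$. Together with the minors of size three, they determine the sum and the product of $b_{ik}b_{kl}b_{li}$ and $b_{ki}b_{lk}b_{il}$. So on each triple, $\partial\alpha=1$ or $\partial\alpha=\partial\beta$.

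The product of $\partial\alpha$ over the four oriented faces of a tetrahedron is $1$. Generically, the product of $\partial\beta$ over a non-empty proper subset of the faces is not $1$. So the same alternative holds on all four faces, and therefore on all triples. Thus $\alpha_{ik}$ or $\alpha_{ik}/\beta_{ik}$ has the form $d_i/d_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
The group $\Aut(G)$ is generated by conjugations in $\GL(n,p)$ and by the inverse transpose. So, up to conjugation and scalar factors, $x$ is represented by $(a,b)$ and $(a^{-\mathsf T},b^{-\mathsf T})$, while $\iota x$ is represented by $(a^{-1},b^{-1})$ and $(a^{\mathsf T},b^{\mathsf T})$. Generically $a$ is not conjugate to any $\zeta a^{-1}$, and $a$ and $b$ have non-zero traces. Then $x=\iota x$ would force $(a,b)$ to be conjugate to $(a^{\mathsf T},b^{\mathsf T})$. Lemma \ref{lem:minors}, applied in an eigenbasis of $a$, excludes this. So $\PP(x=\iota x)=o(1)$.

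Now condition on $a\in\I$, and fix a large $J$. By (E4) and \eqref{eq:eta}, the events $ba^j\in\I$ for $0\le j<J$ are asymptotically pairwise independent. So with probability $1-O(1/J)-o(1)$, at least $J/(2n)$ of them occur. By Proposition \ref{prop:eigen} and invariance, with probability $1-o(1)$ we have $b'a'^j\sim ba^j$ for all such $j$. We also have $a'\sim a$, because the second entry of $\tau\sigma^{-1}(a,b)$ is conjugate to $a$.

Changing the representative of $y$ does not affect these relations, so we may assume that $a'=a$. At least $J/(4n^2)$ of the exponents $j$ share the same scalar $\zeta$ and the same sign $\epsilon$. We absorb $\zeta$ into $b'$. For these $j$, the matrices $b'a^j$ and $(ba^j)^\epsilon$ have the same characteristic polynomial.

Diagonalize $a=\diag(a_1,\dots,a_n)$ over $\overline{\F}_p$. For $I\subseteq\{1,\dots,n\}$, let $a_I=\prod_{i\in I}a_i$, and let $b_I$ be the corresponding principal minor of $b$. Up to sign, the $k$-th coefficient of the characteristic polynomial of $ba^j$ is $\sum_{|I|=k}b_Ia_I^{\,j}$.

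The $a_I$ with $0<|I|<n$ are distinct characters of the diagonal torus of $\SL_n$. Any square matrix $(a_I^{\,j})$ with distinct such $I$ and distinct $j<J$ has generically non-zero determinant. To see this, restrict to a one-parameter subgroup on which the characters remain distinct; the determinant then has a unique term of top degree. We may assume that all these determinants are non-zero, that $b$ is generic in the eigenbasis, and that $J/(4n^2)\ge2^n$.

If $\epsilon=-1$, comparing traces gives
\[
\sum_{|I|=1}b'_Ia_I^{\,j}=\sum_{|I|=n-1}b_Ia_I^{\,j}
\]
for at least $2^n$ exponents $j$. As $n\ge3$, this forces $b_I=0$ for $|I|=n-1$, which is not generic. So $\epsilon=1$, and comparing all coefficients gives $b'_I=b_I$ for every $I$.

By Lemma \ref{lem:minors}, $(a,b')$ is conjugate to $(a,b)$ or to $(a^{\mathsf T},b^{\mathsf T})$ over $\overline{\F}_p$. By the Noether--Deuring theorem, the same holds over $\F_p$. Thus $y\in\{x,\iota x\}$, outside an event of probability $O(1/J)+o(1)$. Since $J$ is arbitrary, the proof is complete.
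\end{proof}

\section{Transitivity for Square-Free Composite Moduli}\label{sec:comp}

As in \cite[Section 5]{MP}, independence between the primes comes from the simplicity of the alternating groups. We do not know the sizes of the orbits, so we first tell them apart in another way. We keep the notation of Section \ref{sec:psl}. For a prime $\ell$, let $\delta_\ell(\Omega)$ be the proportion of points of $\Omega/\iota$ whose $\tau$-cycle has length divisible by $\ell$.

\begin{lem}\label{lem:readp}
For almost every orbit $\Omega$, the prime $p$ is the only prime $\ell>n$ with $0<\delta_\ell(\Omega)<1/(4\cdot n!)$.
\end{lem}

\begin{proof}
Let $(a,b)$ be generic in $\SL_n^2$ or in $\J\times\SL_n$. We claim that its $\tau$-cycle in $\Omega/\iota$ has length equal to the order of $a$ in $G$. Suppose that $h\in\langle a\rangle$ and that $(a,bh)$ gives the same point of $\Omega/\iota$. Generically $a$ is conjugate to no $\zeta a^{-1}$, and to $\zeta a$ only for $\zeta=1$. So for some scalar $\zeta$, the pair $(a,\zeta bh)$ is conjugate to $(a,b)$ or to $(a^{\mathsf T},b^{\mathsf T})$. Hence $\tr\big(b(\zeta h-1)a^j\big)=0$ for all $j$. The algebra $\F_p[a]$ is a Frobenius algebra, so the form $(f,g)\mapsto\tr(bfg)$ on it is non-degenerate for generic $b$. Thus $h$ is scalar, which proves the claim.

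Let $\ell>n$ and $\ell\ne p$. If $\ell\nmid|G|$, then $\delta_\ell=0$. Otherwise $\ell$ divides some $|T_w|$, and by (T) at least $1/(2\cdot n!)$ of the elements of $G$ have order divisible by $\ell$. There are $O(\log p)$ such primes. By (O) and the claim, almost every orbit has $\delta_\ell\ge1/(4\cdot n!)$ for all of them.

Elements of order divisible by $p$ have density $O(1/p)$, so $\delta_p=o(1)$ for almost every orbit. Let $\mathcal E$ be the event that the orbit of $x$ has $\delta_p=0$. By the claim, $\PP(\mathcal E,\ a\in\J)=O(p^{-2})$. Lemma \ref{lem:transfer} gives $\PP(\mathcal E,\ b\in\I)=o(1)$, and then (O) gives $\PP(\mathcal E)=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Let $\mathcal O_p$ consist of the orbits that satisfy Theorem \ref{thm:psl} with $m\ge8$, and Lemma \ref{lem:readp}. Put $m_i=|\Omega_i|/2$. The group $D_{m_i}$ is perfect, and its only simple quotient is $\Alt(m_i)$. By Theorem \ref{thm:psl}, the commutator subgroup $\Gamma'$ maps onto each $D_{m_i}$.

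Suppose that $\Gamma'$ does not map onto $D_{m_i}\times D_{m_j}$ for some $i\ne j$. By Goursat's lemma, its actions on $\Omega_i/\iota$ and $\Omega_j/\iota$ have the same kernel. Then $m_i=m_j$, and there is a unique $\Gamma'$-equivariant bijection between these sets. Since $\Gamma'$ is normal, uniqueness makes the bijection $\Gamma$-equivariant. Lemma \ref{lem:readp} now gives $p_i=p_j$, a contradiction.

A subgroup of a finite product of perfect groups that maps onto every pair of factors is the whole product \cite{Ri}. Hence $\Gamma'$ maps onto $\prod D_{m_i}$, which is transitive on $\prod\Omega_i$.
\end{proof}

\end{document}
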